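\documentclass[10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[theorem]

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rf}{\mathcal{R}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Pad\'e approximants for entire functions]{Pad\'e approximants for entire functions -- a counterexample to the Baker--Gammel--Wills conjecture on every open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
G.A.~Baker, J.L.~Gammel, and J.G.~Wills conjectured in 1961 that some subsequence of the diagonal Pad\'e approximants to an analytic function converges locally uniformly. D.S.~Lubinsky and V.I.~Buslaev disproved this for functions given in a disk, and the case of entire functions has remained open. We construct an \emph{entire} function such that \emph{every} non-empty open subset of the plane contains a pole of \emph{every} diagonal Pad\'e approximant of sufficiently high order. Hence no subsequence converges on any open set, either uniformly or pointwise, and the local and the patchwork forms of the conjecture fail as well. The proof has two parts. We produce periodic continued fractions whose singularities lie in an arbitrarily small disk while their spurious poles stay at prescribed places, and we show how to remove true poles of a continued fraction without losing the spurious ones.
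\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be holomorphic at the origin and put $F(z):=f(1/z)$. For each $n$ there are polynomials $p_n$ and $q_n\not\equiv0$ of degree at most $n$ such that
\begin{equation}
\label{linsys}
q_n(z)F(z)-p_n(z)=\mathcal O\big(z^{-n-1}\big) \quad\mbox{as}\quad z\to\infty .
\end{equation}
Their quotient $[n/n]_F:=p_n/q_n$ is unique, and $[n/n]_f(\zeta):=[n/n]_F(1/\zeta)$ is the $n$-th \emph{diagonal Pad\'e approximant} to $f$ \cite{BGM}. We call $n$ \emph{normal} if $[n/n]_F$ has $n$ poles, counting multiplicities.

The general convergence theorems for these approximants assert convergence in capacity. For entire and meromorphic functions this is the theorem of J.~Nuttall and Ch.~Pommerenke \cite{Nut70,Pom73}, and for functions with branch points it is the theorem of H.~Stahl \cite{St97}. Uniform convergence is obstructed by \emph{spurious poles}, which correspond to no singularity of $f$. For functions with finitely many algebro-logarithmic branch points in generic position, A.I.~Aptekarev and M.L.~Yattselev \cite{AY} described these poles by means of a Jacobi inversion problem on a hyperelliptic surface. For entire functions they can be quite wild: H.~Wallin \cite{Wal74} found one whose approximants are unbounded at every point except the origin.

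Wallin's example leaves room for good subsequences. The conjecture of Baker, Gammel, and Wills \cite{BGW}, also called the Pad\'e conjecture, says that they always exist: \emph{if $f$ is meromorphic in a disk centered at the origin, then a subsequence of $\{[n/n]_f\}$ converges to $f$ locally uniformly in this disk, away from the poles of $f$.} Lubinsky \cite{Lub03} refuted it using the Rogers--Ramanujan continued fraction, and Buslaev \cite{Bus02} gave a counterexample that is hyperelliptic and holomorphic in the disk.

Neither function is entire, and in both examples the approximants do converge near the origin. Several questions therefore survived; see \cite{St97b,Lub03,Lub14} for the variants of the conjecture. The main one is whether it holds for entire functions. This is known for special classes, for instance under total positivity \cite{AE} or very rapid decay of the coefficients, and for a set of entire functions of the second category \cite{Lub85}. In \cite[Section~1]{Lub03} Lubinsky also asked for an analytic function such that no subsequence converges in any neighborhood of the origin, and for one with a regular point near which no subsequence converges uniformly. Baker \cite{Bak05} proposed a \emph{patchwork} form of the conjecture, in which finitely many subsequences share the task of converging on different parts of the domain.

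In this paper we settle all these questions with a single entire function, see Theorem~\ref{thm:main}. The function is given by a continued fraction, and the basic operation is to \emph{fold} such a fraction: at some place we start reading its partial quotients backwards, with opposite signs and slightly perturbed. Exact folding is a classical device of number theory \cite{MF73,PS92}. We show that perturbed folds preserve spurious poles, while their effect on the true singularities can be prescribed with exponential accuracy. Two applications follow. The first moves true poles in the manner of Runge's pole pushing. The second turns two periodic fractions with singularities in the lemniscates $\{|P_0|<1\}$ and $\{|P_1|<1\}$ into one with singularities in $\{|P_0P_1|<1\}$. This makes a certain extremal function plurisubharmonic, much as in E.A.~Poletsky's theory of disk envelopes \cite{Pol93}, and forces it to be identically $-\infty$. The starting point of the construction is a fraction of period three of the kind used by Buslaev.

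The paper is organized as follows. Section~\ref{s:main} contains the definitions, four propositions, and the main theorem. Section~\ref{s:pert} collects facts about small perturbations of continued fractions, and Section~\ref{s:fold} deals with folding. In Section~\ref{s:remove} we remove true poles, and in Section~\ref{s:small} we shrink the singular set of periodic fractions. The main theorem is proved in Section~\ref{s:final}.

\section{Main Results}
\label{s:main}

Throughout, $\ord$ is the order of the pole at infinity, so that $\ord z^k=k$ for $k\in\Z$. A \emph{regular set} is a finite union of bounded Jordan domains with piecewise smooth boundaries and disjoint closures. The constants implied by $\lesssim$ and $\asymp$ never depend on the large parameter $N$.

\subsection{Continued Fractions}

A \emph{word} is a sequence $J=(a_n)_{n\in\Z}$ of polynomials of degree exactly one that coincides with a periodic sequence for all large negative $n$, and with a possibly different one for all large positive $n$. These two periodic words are the left and right \emph{tails} of $J$. A \emph{half-word} is a sequence $(a_n)_{n\geq1}$ of the same kind. We consider the recurrence
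\begin{equation}
\label{rec}
\psi_{n+1}+\psi_{n-1}=a_n(z)\psi_n,
\end{equation}
whose transfer matrices are $\T(a_n)$, where $\T(a):=\left(\begin{smallmatrix}a&-1\\1&0\end{smallmatrix}\right)$. The Wronskian $[\psi,\chi]:=\psi_{n+1}\chi_n-\psi_n\chi_{n+1}$ of two solutions does not depend on $n$.

Let $M$ be a word of period $p$ and let $\Delta$ be the trace of $\T(a_p)\cdots\T(a_1)$. The \emph{spectrum} $\sigma(M):=\Delta^{-1}([-2,2])$ is a finite union of analytic arcs with connected complement. Outside $\sigma(M)$ we have $\Delta=\Lambda+\Lambda^{-1}$, where $\Lambda$ is holomorphic and $|\Lambda|>1$, and $g:=p^{-1}\log|\Lambda|$ is the Green function with pole at infinity. We fix \emph{Floquet solutions} $\phi^\pm$, holomorphic in $\C\setminus\sigma(M)$ and meromorphic at infinity, such that
\[
\phi^\pm_{n+p}=\Lambda^{\pm1}\phi^\pm_n \quad\mbox{and}\quad [\phi^+,\phi^-]=1.
\]

For a word $J$, let $\psi^+$ be the solution of \eqref{rec} that equals $\phi^+$ of the left tail far to the left, and let $\psi^-$ be the solution that equals $\phi^-$ of the right tail far to the right. For a half-word, $\psi^+$ is given instead by $\psi_0^+=0$, $\psi_1^+=1$. Put $W=W(J):=[\psi^+,\psi^-]$. The zeros of $W$ are called \emph{bound states}, and $\sigma(J)$ consists of the bound states and the spectra of the tails. As $z\to\infty$, it holds that
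\begin{equation}
\label{infty}
\frac{\psi^+_{n+1}}{\psi^+_n},\quad \frac{\psi^-_{n-1}}{\psi^-_n},\quad \frac{W}{\psi_n^+\psi_n^-} \;=\; a_n+\mathcal O(1/z).
\end{equation}
The substitution $a_n\mapsto t^{(-1)^n}a_n$, $t\neq0$, only multiplies each $\psi_n^\pm$ by a constant. Words that differ by such a substitution and a shift are called \emph{equivalent}.

A half-word defines the function
\begin{equation}
\label{cf}
F_J:=\frac{\psi_1^-}{\psi_0^-}=\frac{1}{a_1-\dfrac1{a_2-\cdots}},
\end{equation}
which is holomorphic in $\overline\C\setminus\sigma(J)$ because $W=\psi_0^-$. It is classical \cite{BGM} that all indices are normal for $F_J$, that $[n/n]_{F_J}$ is the $n$-th convergent of \eqref{cf}, and that its poles are the zeros of $q_n=\psi^+_{n+1}$.

\subsection{Admissible Words}

Fix a regular set $U$, possibly empty. Its components are called \emph{targets}. They are the places where we want to have spurious poles.

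\begin{definition}
A periodic word $M$ is \emph{admissible} (for $U$) if $\sigma(M)\cap\overline U=\varnothing$ and each of the functions $\phi_n^+,\phi_n^-$, $n\in\Z$, has a zero in each target. A word is admissible if its tails are admissible and each $\psi_n^\pm$ has a zero in each target. A half-word is admissible from $n_0$ on if its tail is admissible and each $\psi_n^+$, $n\geq n_0$, has a zero in each target.
\end{definition}

The first two propositions say that bound states can be brought arbitrarily close to the spectra of the tails.

\begin{proposition}
\label{prop:remove}
Let $J$ be an admissible word, or a half-word admissible from $n_0$ on. Let $D\supset\sigma(J)$ be a connected regular set with $\overline D\cap\overline U=\varnothing$, and let $G\Subset D$ be a regular set containing the spectra of the tails. Given $n_*$ and $\varepsilon>0$, there is a word or half-word $J'$, admissible in the same sense, that coincides with $J$ for $n\leq n_*$, has the same tails up to a shift, and satisfies $\sigma(J')\subset G$. In the case of half-words, $|F_{J'}-F_J|<\varepsilon$ outside $D$.
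\end{proposition}

\begin{proposition}
\label{prop:join}
Let $M_0,M_1$ be admissible periodic words whose spectra lie in a regular set $G$ with $\overline G\cap\overline U=\varnothing$. Then there is an admissible word with spectrum in $G$ whose left tail is $M_0$ and whose right tail is equivalent to $M_1$.
\end{proposition}

The next two propositions concern periodic words.

\begin{proposition}
\label{prop:product}
Let $P_0,P_1$ be polynomials of the same positive degree such that $|P_0|,|P_1|>1$ on $\overline U$. If each of the sets $\{|P_i|<1\}$ contains the spectrum of an admissible periodic word, then so does $\{|P_0P_1|<1\}$.
\end{proposition}

\begin{proposition}
\label{prop:small}
If $0\notin\overline U$, then every disk $\{|z|<r\}$ contains the spectrum of an admissible periodic word.
\end{proposition}

\begin{remark}
A periodic fraction \eqref{cf} is a rational function on the curve $w^2=\Delta^2(z)-4$, and the zeros of $\phi_n^\pm$ are the counterpart of the divisors solving the Jacobi inversion problem in \cite{AY}. Proposition~\ref{prop:small} says that, however small the set of branch points is, the whole orbit of such a divisor can keep points above prescribed places on both sheets.
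\end{remark}

Propositions~\ref{prop:remove} and~\ref{prop:join} are proved in Section~\ref{s:remove}, and Propositions~\ref{prop:product} and~\ref{prop:small} in Section~\ref{s:small}.

\subsection{Main Theorem}

\begin{theorem}
\label{thm:main}
There exists an entire function $f$, with all indices normal, that has the following property. For every non-empty open set $V\subset\C$ there is $n_V$ such that $[n/n]_f$ has a pole in $V$ for each $n\geq n_V$.
\end{theorem}

\begin{remark}
The full sequence $\{[n/n]_f\}$ nevertheless converges to $f$ in capacity, by the Nuttall--Pommerenke theorem.
\end{remark}

\begin{remark}
The construction gives no bound on the growth of $f$. No claim is made about functions of finite order.
\end{remark}

\begin{corollary}
\label{cor:main}
No subsequence of $\{[n/n]_f\}$ converges to $f$ uniformly on a non-empty open set. Moreover, given finitely or countably many subsequences, there is a dense $G_\delta$ subset of $\C$ at each point of which all of them are unbounded.
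\end{corollary}

\section{Perturbations of Words}
\label{s:pert}

\subsection{Stability}

For $z\notin\sigma(J)$, the operator $\psi\mapsto(a_n\psi_n-\psi_{n+1}-\psi_{n-1})_n$ is invertible in $\ell^2$, and its inverse is the Green matrix
\[
\Gr_{nl}=\Gr_{ln}=\psi_n^+\psi_l^-/W,\qquad n\leq l.
\]
For $z\in\sigma(J)$ it is not invertible. Observe that $\Gr_{11}=F_J$ for a half-word.

Let $\Rf$ be a finite collection of words and half-words that contains the tails of its members. We say that a sequence $\{J_N\}$ \emph{follows} $\Rf$ if, however the $J_N$ are shifted, every subsequence has a further subsequence that converges entrywise to a shift of a member of $\Rf$.

\begin{lemma}
\label{lem:stab}
Let $\{J_N\}$ follow $\Rf$, and let $X\subset\C$ be a closed set disjoint from the spectra of the members of $\Rf$. Then for large $N$ we have $X\cap\sigma(J_N)=\varnothing$ and $|\Gr_{nl}(J_N)|\lesssim e^{-c|n-l|}$ on $X$ with some $c>0$. Entrywise convergence of shifts of $J_N$ implies entrywise convergence of their Green matrices, uniformly on $X$. If the members of $\Rf$ are admissible, then so is $J_N$ for large $N$ (for half-words, from the same $n_0$ on).
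\end{lemma}

\begin{proof}
By periodicity of the tails, the members of $\Rf$ satisfy $|\Gr_{nl}|\leq Ce^{-4c|n-l|}$ on $X$. Given $k$ and $\varepsilon$, for large $N$ each segment $[l-k,l+k]$ of $J_N$ is $\varepsilon$-close to the corresponding segment of a shifted member of $\Rf$. Form the matrix whose $l$-th column is the $l$-th column of the Green matrix of that member. The operator of $J_N$ maps it to the identity plus a matrix with entries $\mathcal O\big((\varepsilon+e^{-2ck})e^{-2c|n-l|}\big)$. A Neumann series gives the first assertion. The second follows since any limit of the Green matrices inverts the limiting operator.

The tails of $J_N$ follow the collection of the periodic members of $\Rf$, so their spectra miss $\overline U$. Suppose that $\psi^+_{n}(J_N)$, $n=n(N)$, has no zero in some target for infinitely many $N$. Shift $n$ to $0$ and pass to a limit. For the limiting word, $\psi_0^+/\psi_{-1}^+$ has positive winding number along a small circle in this target that avoids all the spectra. This quotient equals $\Gr_{0,0}/\Gr_{-1,0}$, so the winding number is also positive for $J_N$ with large $N$, a contradiction. The same argument applies to $\psi^-$ and to the tails.
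\end{proof}

Suppose that $J_N$ differs from a fixed word $R$ in finitely many entries, and that the sum of the moduli of the changes in the coefficients tends to zero. Variation of constants and Gronwall's inequality then show that
\begin{equation}
\label{lev}
\psi_n^\pm(J_N)=\psi_n^\pm(R)+o\big(|\psi_n^\pm(R)|+|\psi_{n+1}^\pm(R)|\big), \qquad W(J_N)/W(R)\to1,
\end{equation}
uniformly in $n$ and locally uniformly in $\C\setminus\sigma(R)$. The last quotient is holomorphic at infinity, so it converges there as well.

\subsection{Entries of Higher Degree}

\begin{lemma}
\label{lem:block}
Let $a$ be a polynomial of degree $k\geq1$. Then $\T(a)$ is the limit of products $\T(b_k)\cdots\T(b_1)\diag(t,1/t)$, $\deg b_j=1$, with the following property. Replace an entry $a_0=a$ of \eqref{rec} by these products, and let solutions of the new recurrences converge, outside the inserted string, to a solution $\psi$ of the old one. Then each of their $k$ values inside the string converges, after multiplication by constants and along a subsequence, to $A\psi_0$ for some polynomial $A\not\equiv0$.
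\end{lemma}

\begin{proof}
Let $c\to1$ through polynomials of degree less than $k$. Define $\tilde c$ and $d$ by $c\tilde c-ad=1$, $\deg\tilde c<k$. Then $\tilde c\to1$ and $d\to0$. For generic $c$ the first $k$ Hankel determinants of $c/a$ are non-zero, and the Euclidean algorithm writes $\left(\begin{smallmatrix}a&-\tilde c\\ c&-d\end{smallmatrix}\right)$ as a product of the required form. A value inside the string is a multiple of $A\psi_0-B\psi_{-1}$, where $B/A$ is a convergent of $\tilde c/a$ and $\deg A<k$. Normalize $A$ to have unit norm. Since $B$ is the polynomial part of $A\tilde c/a$, it tends to zero.
\end{proof}

Thus, by Hurwitz's theorem, the values inside the string inherit the zeros of $\psi_0$. The diagonal factors are removed by means of the identity $\mathcal D\,\T(b)\,\mathcal D=\T(t^2b)$, $\mathcal D=\diag(t,1/t)$. A single factor can be moved to $+\infty$, which replaces the right tail by an equivalent one. In a periodic sequence of odd period, the factors can be collected into one per period and then removed by a conjugation.

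\subsection{General Position}

\begin{lemma}
\label{lem:generic}
Let $M$ be an admissible periodic word, $O\supset\sigma(M)$ an open set, and $\Sigma$ a finite union of rectifiable arcs. Then there is an admissible periodic word with spectrum in $O\setminus\Sigma$.
\end{lemma}

\begin{proof}
Let $M_\tau$ have the entries $a_n(z-\tau)$. Consider the word made of $k$ periods of $M$ and $k$ periods of $M_\tau$ in alternation. For small $\tau$, Lemma~\ref{lem:stab} shows that this word and its small translates are admissible and have spectrum in $O$, whatever $k$ is. Off $\sigma(M)\cup\sigma(M_\tau)$ its trace is
\[
\Delta_k(z)=\big(c(z,z-\tau)+o(1)\big)\Lambda^k(z)\Lambda^k(z-\tau),\qquad k\to\infty,
\]
where $c(z,w)$ is the trace of the product of the dominant eigenprojections at $z$ and $w$. It is holomorphic in $(\C\setminus\sigma(M))^2$, and $c(z,z)=1$. Hence we can fix a small $\tau$ such that $c(z,z-\tau)\neq0$ for almost every $z$ and $\sigma(M)\cap\sigma(M_\tau)$ is finite.

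The subharmonic functions $v_k:=(kp)^{-1}\log|\Delta_k|$ then converge in $L^1_{loc}$ to $v(z):=g(z)+g(z-\tau)$. Their gradients are Cauchy transforms of weak$^*$ convergent measures supported in a fixed disk, so they also converge in $L^1_{loc}$. Estimating a function on an arc by its mean and its variation, we get
\[
\int_{|w|<1}\sup_{z\in\Sigma}|v_k-v|(z-w)\,dA(w)\to0 .
\]
Since $v>0$ outside a finite set, there are arbitrarily small $w$ and large $k$ for which $|\Delta_k(z-w)|>2$ on $\Sigma$. The translate by $w$ is the required word.
\end{proof}

\subsection{Reflection Coefficients}

Define $\mu=\mu(J)$ and $\nu=\nu(J)$ outside $\sigma(J)$ by
\[
\psi^+=W(\phi^+-\mu\phi^-)\quad\mbox{far to the right},\qquad \psi^-=W(\phi^--\nu\phi^+)\quad\mbox{far to the left},
\]
where $\phi^\pm$ belong to the corresponding tail. If finitely many entries vary with velocities $\dot a_n=\delta_n$, then $[\dot\psi^+,\psi^+]$ increases by $\delta_n(\psi_n^+)^2$ at the place $n$. Therefore,
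\begin{equation}
\label{var}
\dot\mu=W^{-2}\sum_n\delta_n(\psi_n^+)^2 .
\end{equation}
The next lemma inverts \eqref{var} approximately. It is a discrete version of the expansion in squared solutions that goes back to G.~Borg \cite{Borg}.

\begin{lemma}
\label{lem:control}
Let $G$ be a regular set containing the spectrum of the right tail of a word $J$, and let $l<r$. Let $f$ be holomorphic on $\C\setminus G$ with $f\cdot(\psi_r^-)^2=\mathcal O(1/z)$ at infinity, and put $I(\chi):=\frac1{2\pi i}\oint_{\partial G}f\chi\,dt$. There are polynomials $\delta_n$, $l<n\leq r$, of degree at most one, depending holomorphically on $J$ and $f$, with the following property. Let $z\notin\overline G\cup\sigma(J)$, and let $B$ bound the moduli of
\[
I(\psi_n^-\psi_k^-)\quad\mbox{and}\quad I\big(\psi_n^-\psi_k^-/(z-\cdot)\big),\qquad l\leq n,k\leq r+1,\quad |n-k|\leq1.
\]
Then the coefficients of $\delta_n$ are $\mathcal O((r-l)B)$, and at the point $z$
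\begin{equation}
\label{control}
\dot\mu=f+\mathcal O\Big((r-l)B\,\big(|\psi_l^+|^2+|\psi_{l+1}^+|^2\big)|W|^{-2}\Big).
\end{equation}
The constants depend only on a bound for the coefficients of $J$.
\end{lemma}

\begin{proof}
Write $\psi_n=\psi_n^+(z)$, $\chi_n=\psi_n^-(t)$, $\pi_n=\psi_n\psi_{n+1}$, and $w_n=\psi_{n+1}\chi_n-\psi_n\chi_{n+1}$. Let $s_n$ be the leading coefficient of $a_n$. By \eqref{rec}, $w_n-w_{n-1}=s_n(z-t)\psi_n\chi_n$, whence
\[
\frac{w_n^2-w_{n-1}^2}{z-t}=s_n\Big(\chi_n^2(\pi_n-\pi_{n-1})-\chi_n(\chi_{n+1}-\chi_{n-1})\psi_n^2\Big).
\]
Sum over $l<n\leq r$ and apply $I$. As a function of $t$, $fw_r^2$ is holomorphic outside $G$ and vanishes at infinity. Thus, Cauchy's formula gives $I\big(w_r^2/(z-\cdot)\big)=f(z)W^2(z)$. The term with $w_l^2$ is $\mathcal O\big(B(|\psi_l|^2+|\psi_{l+1}|^2)\big)$. On the right-hand side, substitute
\[
\pi_n=(-1)^{n-l}\pi_l+\sum_{k=l+1}^n(-1)^{n-k}a_k\psi_k^2,
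\]
which follows from $\pi_n+\pi_{n-1}=a_n\psi_n^2$. The result is $\sum\delta_n\psi_n^2+\mathcal O((r-l)B)\pi_l$ with $\delta_n$ as stated. It remains to use \eqref{var}.
\end{proof}

The reflection $n\mapsto-n$ gives the analogous statement for $\nu$.

\section{Folded Words}
\label{s:fold}

\subsection{Walks}

A \emph{walk} consists of words $J^j$ and turning places $n_j\in\Z$. Its $j$-th \emph{pass} goes along $J^j$ from $n_j$ to $n_{j+1}$, and the directions of the passes alternate. We require that $J^{j-1}$ and $J^j$ coincide beyond the turn, that is, for $n>n_j$ at a right turn and for $n<n_j$ at a left turn. A walk is either periodic in $j$ or finite. In a finite walk, $J^0$ may be a half-word and is traversed from its left end, and the last pass does not end.

The \emph{folded sequence} lists the entries met along the walk, with the sign $+$ on the passes to the right and the sign $-$ on the passes to the left. At the turn $n_j$ it has the single entry $\pm(a^{j-1}_{n_j}-a^j_{n_j})$, with the sign of the incoming pass. Its solutions are described as follows. Take a solution $\Psi$ of \eqref{rec} for each $J^j$ in such a way that consecutive ones coincide at the turn and beyond it, and list their values along the walk, with the factor $(-1)^n$ on the passes to the left and with suitable constant signs. Indeed, at a right turn $c$ from $J$ to $J'$ we have
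\[
(a_c-a_c')\Psi_c-\Psi_{c-1}=\Psi_{c+1}-a'_c\Psi_c=-\Psi'_{c-1},
\]
and left turns are symmetric.

Put $W_j:=W(J^j)$, and let
\[
\theta_j:=\mu(J^j)-\mu(J^{j-1})\quad\mbox{or}\quad\theta_j:=\nu(J^j)-\nu(J^{j-1})
\]
at a right or a left turn, respectively. On the $j$-th pass, denote by $\psi^\uparrow$ the one of $\psi^\pm(J^j)$ that grows in the direction of travel, and by $\psi^\downarrow$ the other one. Comparing the coefficients of $\phi^\pm$ beyond each turn, we find that
\begin{equation}
\label{coef}
\Psi=\frac{c_{j+1}\psi^\uparrow+c_j\psi^\downarrow}{W_j},\qquad\mbox{where}\qquad \frac{c_{j+1}}{W_j}=\theta_jc_j+\frac{c_{j-1}}{W_{j-1}} .
\end{equation}
For a pass between two turns, set $\rho_j:=W_j^2\theta_j\theta_{j+1}$.

At a right turn, $\theta_j=[\psi^+(J^j),\psi^+(J^{j-1})]/(W_jW_{j-1})$, with the Wronskian taken at $n_j$. Hence, by \eqref{infty}, at every turn
\begin{equation}
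\label{order}
\ord\big(\theta_j(\psi^\uparrow_{n_j})^2\big)\leq-1,
\end{equation}
with equality exactly when the entry at the turn has degree one. Consequently, $\ord\rho_j\leq2|n_{j+1}-n_j|$, with equality exactly when this is so at both ends of the pass.

\subsection{Persistence of Spurious Poles}

\begin{lemma}
\label{lem:walk}
Let the members of $\Rf$ be admissible. Let $\Omega\supset\overline U$ be a domain in $\C$ with bounded complement that misses their spectra. Consider a sequence of walks, each with at least two turns, such that as $N\to\infty$
\begin{itemize}
\item[(a)] any choice of one word $J^j$ from each walk follows $\Rf$;
\item[(b)] $\theta_j(\psi^\uparrow_{n_j})^2\to0$ locally uniformly in $\Omega$ and uniformly in $j$;
\item[(c)] $|\rho_j|\geq5$ in $\Omega$ and $\ord\rho_j=2|n_{j+1}-n_j|$.
\end{itemize}
Then for large $N$ the folded sequence $J'$ is an admissible word or half-word, and $\sigma(J')\cap\Omega=\varnothing$. If $J^0$ is a half-word, then $|F_{J'}-F_{J^0}|\leq2/|W_0^2\theta_1|$ in $\Omega$. If the walk is periodic, then the multiplier of $J'$ satisfies
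\begin{equation}
\label{mult}
\Lambda^2=\prod_j\rho_j\xi_j^2\quad\mbox{in}\quad\Omega,
\end{equation}
where the product is taken over a period and the $\xi_j$ are holomorphic with $|\xi_j-1|\leq1/2$.
\end{lemma}

\begin{proof}
By (c), all entries of $J'$ have degree one and the $\theta_j$ do not vanish in $\Omega$. Write $c_{j+1}/c_j=W_j\theta_j\xi_j$. Then \eqref{coef} becomes $\xi_{j+1}=1+1/(\rho_j\xi_j)$. As in Worpitzky's theorem, this map sends the disk $|\xi-1|\leq1/2$ into a smaller concentric one.

For a finite walk, $\psi^+(J')$ corresponds to $c_0=0$ and $\xi_1=1$. All the subsequent $c_j$ are non-zero, so there are no bound states in $\Omega$. For a periodic walk, take the attracting periodic orbit $\{\xi_j\}$. It gives a Floquet solution whose multiplier satisfies \eqref{mult}, and thus has modulus greater than one. The solution $\psi^-(J')$ is obtained in the same way from the reversed walk. On $J^0$ it is proportional to $\psi^+-W_0\theta_1\xi\psi^-$ with $|\xi-1|\leq1/2$, which gives the bound on $F_{J'}-F_{J^0}$.

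It remains to find a zero of each $\Psi_n$ in each target, where $\Psi$ represents $\psi^+(J')$; the reversed walk is treated in the same way. On the initial pass of a finite walk, $\Psi=\psi^+(J^0)$ and Lemma~\ref{lem:stab} applies. Otherwise, suppose that for infinitely many $N$ there is a place $n$ on some pass $j$ such that $\Psi_n$ has no zero in a target $U_*$. Put $k:=|n-n_j|$ and
\[
h:=\frac{c_{j+1}\psi_n^\uparrow}{c_j\psi_n^\downarrow}=h_0h_1,\qquad h_0:=\frac{\theta_j\xi_j(\psi^\uparrow_{n_j})^2}{\Gr_{n_jn_j}},\qquad h_1:=\frac{\Gr_{nn}\Gr_{n_jn_j}}{\Gr_{nn_j}^2},
\]
where $\Gr=\Gr(J^j)$. Then $h\neq-1$ in $U_*$. The zeros and poles of $h$ in $\Omega$ are the zeros of $\psi_n^\uparrow$ and $\psi_n^\downarrow$, respectively.

Pass to a subsequence along which the shifts of $J^j$ centered at $n$ and at $n_j$ converge. By Lemma~\ref{lem:stab}, the zeros of $\psi^\uparrow$ and $\psi^\downarrow$ at these two places converge to a discrete bounded subset $Z$ of $\Omega$. By Montel's theorem, we may assume that $h$ converges in $U_*\setminus Z$ to $0$, to $\infty$, or to a zero-free holomorphic function.

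The limit of the shifts centered at $n$ is admissible. So there is a point of $U_*$ that attracts zeros of $\psi_n^\uparrow$, and it attracts no zeros of $\psi_n^\downarrow$ because it is not a bound state. If $h\to\infty$, Rouch\'e's theorem shows that $h=-1$ near this point. If $h\to0$, the same argument applies to $1/h$. Therefore $\log|h|$ is locally bounded in $U_*\setminus Z$.

By (b), $h_0\to0$ in $\Omega\setminus Z$, and hence $k\to\infty$. By equality in \eqref{order}, $h_0$ is holomorphic and non-vanishing in a fixed neighborhood of infinity. Thus $-k^{-1}\log|h_0|$ is eventually positive and harmonic on each compact subset of $(\Omega\setminus Z)\cup\{\infty\}$. By Lemma~\ref{lem:stab}, $k^{-1}\log|h_1|$ is eventually positive, harmonic, and bounded on each compact subset of $\Omega\setminus Z$, and by \eqref{infty} it equals $2\log|z|+\mathcal O(1)$ near infinity, uniformly in $N$. The difference of these two functions tends to zero in $U_*\setminus Z$. By Harnack's theorem and the identity theorem, they have a common limit in $\Omega\setminus Z$ along a subsequence. This limit would be both bounded and unbounded at infinity, a contradiction.
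\end{proof}

\section{Removal of Bound States}
\label{s:remove}

\subsection{One Step}

The \emph{reversal} of a periodic word $(a_n)$ is $(-a_{-n})$. It has the same spectrum and is admissible together with $(a_n)$.

\begin{lemma}
\label{lem:step}
Let $J$ and $D$ be as in Proposition~\ref{prop:remove}, and let $M$ be the right tail of $J$. Let $G\Subset D$ be a regular set containing the spectra of the tails, and let $\Gamma\subset D\setminus\overline G$ be compact. There is $\eta>0$, depending only on $\sigma(M),G,D,\Gamma$, with the following property. Given $y\in\Gamma$, $n_*$, and $\varepsilon>0$, there is an admissible $J'$ that coincides with $J$ for $n\leq n_*$, whose right tail is a shifted reversal of $M$, and whose spectrum lies in the $\varepsilon$-neighborhood of
\[
\overline G\cup\{y\}\cup\{z\in\sigma(J):~|z-y|>\eta\}.
\]
In the case of half-words, $|F_{J'}-F_J|<\varepsilon$ outside $D$.
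\end{lemma}

\begin{proof}
We construct a walk with three turns. First we choose the desired jumps $\theta_j$, and then we realize them.

\emph{Step 1: parameters.} Let $p,\Lambda,g,\phi^\pm$ belong to $M$, and fix $z_0\in\sigma(M)$. Choose $\kappa>0$ such that $g\geq5\kappa$ outside $G$, and $d>0$ such that the disks $|z-y|\leq d$, $y\in\Gamma$, lie in $D\setminus\overline G$. Choose $s>0$ so small that the function
\[
h(z):=2g(z)-4\kappa+sp\big(\log|z-y|-g(z)\big)
\]
satisfies
\begin{equation}
\label{hbound}
|h-2g+4\kappa|\leq\kappa\quad\mbox{for}\quad|z-y|\geq d.
\end{equation}
Finally, choose $\eta$ so that $h<0$ for $|z-y|\leq\eta$. These choices can be made uniformly in $y\in\Gamma$. For large multiples $N$ of $2p$, put
\[
f_1:=e^{-\kappa N}(z-z_0)\Lambda^{N/p},\qquad H:=e^{-4\kappa N}\Lambda^{2N/p}\big((z-y)^p/\Lambda\big)^{\lfloor sN\rfloor}.
\]
Then $|f_1|\asymp e^{N(g-\kappa)}$ and $|H|\asymp e^{Nh}$ on compact sets that avoid $\sigma(M)$ and $y$.

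\emph{Step 2: the other two jumps.} Far to the right, $\psi^+(J)=\alpha\phi^++\beta\phi^-$, where $\alpha=W(J)$ and $\beta$ have no common zeros. Enlarging $G$ arbitrarily little, we may assume that $\alpha\neq0$ on $\partial G$. Let $S$ be the finite set of zeros of $\alpha$ outside $G$, and $S_0:=S\cap\{h<0\}$. The function $\tilde\alpha:=\alpha+\beta/f_1$ tends to $\alpha$ outside $G$, and its zeros there are close to $S$. Put $\alpha^*:=\tilde\alpha-H/\beta$ near $S_0$ and $\alpha^*:=\tilde\alpha$ near $S\setminus S_0$. Then $\alpha^*\to\alpha$ near $S$, and
\begin{equation}
\label{polar}
\frac{\beta}{\alpha^*}-\frac\beta{\tilde\alpha}=\frac{H}{\tilde\alpha\alpha^*}\quad\mbox{near}\quad S_0 .
\end{equation}

Choose zero-free meromorphic functions $u,v$ in $\C\setminus\{z_0\}$ with $\ord u=-1$ and $\ord v=1$, such that $u$ has the principal parts of $\beta/\alpha^*$ near $S$, $v$ has those of $1/(\tilde\alpha\alpha^*)$ near $S_0$, and there are no other poles. They can be taken in the form $(z-z_0)^k\exp\{Q(1/(z-z_0))\}/b(z)$, where $b$ is the monic polynomial vanishing at the poles and $Q$ is found by Hermite interpolation. With this choice they converge off $S$ to zero-free limits as $N\to\infty$. Put
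\[
X:=f_1-\beta/\tilde\alpha+u .
\]
By \eqref{polar}, $X-Hv$ is holomorphic in $\C\setminus G$. Let $\Pi$ be the sum of the principal parts of $X/H$ in $\C\setminus G$. By \eqref{hbound}, $|X/H|\lesssim e^{-\kappa N}$ on $\partial G$ and $\partial D$, and $X/H$ vanishes at infinity. Thus, by Cauchy's formula on $\partial G$,
\begin{equation}
\label{cauchy}
\Pi\to0\quad\mbox{in}\quad G,\qquad X/H-\Pi\to0\quad\mbox{in}\quad\C\setminus\overline G .
\end{equation}
Define
\[
f_2:=H(v-\Pi)/f_1^2\quad\mbox{and}\quad f_3:=f_1^2/u .
\]
The functions $f_1,f_2,f_3$ are holomorphic in $\C\setminus\sigma(M)$, and their orders at infinity are $N+1$, $-1$, and $2N+3$. For small $\delta>0$ they are $\mathcal O(e^{-\kappa N/2})$ on $\{g=\delta\}$. With $\vartheta:=f_1+\beta/\alpha$, a direct computation gives
\begin{equation}
\label{model}
\alpha\big(f_3(1+\vartheta f_2)+\vartheta\big)=\frac{f_1\tilde\alpha}{u}\big(f_1^2f_2+X\big)=f_1H\,\frac{\tilde\alpha}u\Big(v+\frac XH-\Pi\Big).
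\end{equation}

\emph{Step 3: the walk.} Let $e:=\ord\phi_0^-$ and put $n_1:=e+N/2+1$, $n_2:=e+1$, $n_3:=e+N+2$. Then $f_1(\phi^-_{n_1})^2$, $f_2(\phi^+_{n_2})^2$, and $f_3(\phi^-_{n_3})^2$ all have order $-1$.

Fix a large integer $C$, and then $\delta>0$ much smaller than $\kappa/C$. Apply Lemma~\ref{lem:control} with the set $\{g<\delta\}$, $f=f_1$, $l=-CN$, and $r=n_1$ to the words that differ from $M$ only for $|n|\leq CN$, and by at most $N^{-2}$ there. By \eqref{lev}, we may take $B\lesssim e^{-\kappa N/2+2\delta CN}\leq e^{-\kappa N/4}$. So the lemma gives an exponentially small vector field on this set of words. Let $J^1$ be the image of $M$ under its flow at time one. By \eqref{control},
\[
\mu(J^1)=f_1+\mathcal O\big(e^{-\kappa CN}\big)\quad\mbox{on}\quad\overline D\setminus G .
\]
In the same way, change $J^1$ at the places $n\geq n_2$ to get $J^2$ so that $\nu$ increases by $f_2/W_1^2$. Then change $J^2$ at the places $n\leq n_3$ to get $J^3$ so that $\mu$ increases by $f_3W_1^2/W_2^2$. The errors are of the same size. Here $W_1,W_2,W_3\to1$ uniformly on $\{g\geq\delta\}$ by \eqref{lev}.

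Consider the walk $J^0:=J,J^1,J^2,J^3$ with the turns $n_1,n_2,n_3$, and let $J'$ be the folded sequence. Since $\mu(J)=-\beta/\alpha$, the functions $\theta_1$, $\hat\theta_2:=W_1^2\theta_2$, and $\hat\theta_3:=W_2^2\theta_3/W_1^2$ differ from $\vartheta,f_2,f_3$ by $\mathcal O(e^{-\kappa CN})$ on $\overline D\setminus G$.

\emph{Step 4: conclusion.} If $C$ is large, the quotients of $\theta_1,\theta_2,\theta_3$ by $f_1$, $Hv/f_1^2$, $f_3$ tend to $1$ on $\partial D$. By \eqref{order} and the maximum principle, they do so uniformly outside $D$. Hence
\[
\rho_1=(1+o(1))Hv/f_1\quad\mbox{and}\quad\rho_2=(1+o(1))Hv/u
\]
there, and \eqref{hbound} gives conditions (b) and (c) of Lemma~\ref{lem:walk} for $\Omega=\C\setminus\overline D$. Therefore $J'$ is admissible and has no spectrum outside $\overline D$, and in the case of half-words $F_{J'}\to F_J$ outside $D$.

Solving \eqref{coef} with $c_0=0$ and $c_1=\alpha$, we see that the bound states of $J'$ outside $G$ are the zeros of
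\[
c_4=\frac{W_1W_3}{W_2}\,\alpha\big(\hat\theta_3(1+\theta_1\hat\theta_2)+\theta_1\big).
\]
Take $\varepsilon'\in(0,\varepsilon)$ small enough that $S\setminus\{y\}$ does not meet the disk $|z-y|\leq\varepsilon'$. Let $C$ be so large that the errors $\mathcal O(e^{-\kappa CN})$ contribute $o(|f_1H|)$ to $c_4$ for $|z-y|\geq\varepsilon'$. By \eqref{cauchy} and \eqref{model}, $c_4/(f_1H)$ then has the same limit as $\tilde\alpha v/u$ on the part of $\overline D\setminus(\overline G\cup S)$ where $|z-y|\geq\varepsilon'$. This limit has no zeros. Its winding number around each point of $S_0$ is zero, because near such a point $v$ has as many poles as $\tilde\alpha/u$ has zeros. So, for large $N$, the zeros of $c_4$ lie within $\varepsilon$ of $\overline G\cup\{y\}\cup(S\setminus S_0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:remove}}

Choose a regular set $G_*\Subset G$ containing the spectra of the tails. Join each of the finitely many bound states outside $G$ to a point of $G\setminus\overline G_*$ by a path in $D\setminus\overline G_*$. Let $\Gamma$ be the union of these paths, and let $\eta$ be given by Lemma~\ref{lem:step} for $G_*$. Apply the lemma successively with $y$ running along the first path in steps of length at most $\eta/2$, then along the second path, and so on, always with very small $\varepsilon$. Each step removes the bound states near the previous point of the path, and creates new ones only near the current point, near $\overline G_*$, or near the remaining old ones. At the end the spectrum lies in $G$. Repeating the last step if necessary, we make the number of steps even, which restores the right tail. \qed

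\subsection{Proof of Proposition~\ref{prop:join}}

Take the entries of $M_0$ for $n<0$, those of $M_1$ for $n>0$, and $a_0:=C\prod(z-y_i)$, with one point $y_i$ in each target (and $a_0:=z$ if $U=\varnothing$). The functions $\psi_n^+$, $n\leq0$, are Floquet solutions of $M_0$ and have zeros in each target.

Let $\chi$ be the solution for $M_1$ with $\chi_0=0$, $\chi_1=1$, and let $g$ be the Green function of $M_1$. For generic $y_i$, the quantities $|\chi_n|e^{-ng}$, $n\geq1$, and $|\psi_0^+|$ are bounded below near $y_i$. As $C\to\infty$,
\[
C^{-1}\psi_n^+=\psi_0^+\chi_n\prod(z-y_i)+o(e^{ng})\quad\mbox{uniformly in}\quad n\geq1.
\]
By Rouch\'e's theorem, each $\psi_n^+$, $n\geq1$, has a zero near each $y_i$. The same holds for $\psi_n^-$, $n\leq-1$. Fix $C$ and replace $a_0$ by a string from Lemma~\ref{lem:block}. These zeros persist, by the same estimate, and the values inside the string inherit the zeros of $\psi_0^\pm$. We obtain an admissible word $J$ with the required tails.

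Some of its bound states may lie in $\overline U$. Let $Y$ be the finite set of points of $\overline U$ at which some $\psi_n^+$, $n\leq0$, some $\psi_n^-$, $n\geq1$, or some $\phi_n^\pm$ of a tail vanishes. It does not depend on $a_0,a_1$. The derivatives of $W$ with respect to the constant terms of $a_0,a_1$ are $\psi_0^+\psi_0^-$ and $\psi_1^+\psi_1^-$, which cannot both vanish at a bound state. So a small perturbation, which preserves admissibility by Lemma~\ref{lem:stab}, makes $W\neq0$ on $Y$. Since $\psi^+$ and $\psi^-$ are proportional at a bound state, no $\psi_n^\pm$ now vanishes at a bound state in $\overline U$.

In each target choose a zero of each $\psi_n^\pm$ and of each $\phi_n^\pm$ of the tails, in such a way that the chosen points accumulate only at zeros of the Floquet solutions in that target. Enclose them in a smaller Jordan domain whose closure contains no bound states. Then $J$ is admissible for the union $U'$ of these domains. There is a connected regular set $D$ containing $\overline G\cup\sigma(J)$ with $\overline D\cap\overline{U'}=\varnothing$. It remains to apply Proposition~\ref{prop:remove} with $U'$ in place of $U$. \qed

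\section{Periodic Words with Small Spectrum}
\label{s:small}

\subsection{Proof of Proposition~\ref{prop:product}}

We join the two given words and walk back and forth across the junction.

\emph{Step 1: preparation.} Let $m:=\deg P_i$ and $u_i:=m^{-1}\log|P_i|$. Choose admissible periodic words $M_i$ and $\kappa>0$ such that $u_i<-3\kappa$ on $\sigma(M_i)$. By Lemma~\ref{lem:generic}, applied twice, we may assume that $\sigma(M_0)$, $\sigma(M_1)$, and the curve $\Sigma:=\{u_0+u_1=-\kappa\}$ are pairwise disjoint. By the maximum principle, the Green functions satisfy
\begin{equation}
\label{green}
g_i\geq u_i+3\kappa .
\end{equation}
Take regular sets $\sigma(M_i)\subset G_i\Subset G_i'\Subset G_i''\Subset\{u_i<-3\kappa\}$ such that $\overline{G_0''}$, $\overline{G_1''}$, and $\Sigma$ are still pairwise disjoint. The set
\[
\Omega:=\{u_0+u_1>-\kappa\}\setminus\big(\overline{G_0''}\cup\overline{G_1''}\big)
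\]
is a domain containing $\overline U$. By Proposition~\ref{prop:join}, there is an admissible word $R$ with spectrum in $G_0\cup G_1$ that coincides with $M_0$ for $n\leq0$ and whose right tail is equivalent to $M_1$.

Let $N$ be a large multiple of $m$. Denote by $\mathcal B$ the set of words that differ from $R$ only for $|n|\leq N$, and by less than $N^{-2}$ there. For $J\in\mathcal B$, factor
\[
W(J)=D_0(J)D_1(J),
\]
where $D_i$ is holomorphic and zero-free outside $\overline G_i$ and meromorphic at infinity. For $J=R$ this is done by dividing $W$ by a rational function with the same winding numbers and splitting the logarithm by Cauchy integrals. For other $J$ we split $\log(W(J)/W(R))$. By \eqref{lev}, $D_i(J)/D_i(R)\to1$ uniformly outside $G_i'$. Put
\[
A_i:=e^{2\kappa N}P_i^{2N/m}(z-z_i)^{k_i}\quad\mbox{and}\quad f_i(J):=A_i/D_i^2(J),
\]
where $z_i$ is a zero of $P_i$. The integers $k_i$, independent of $N$, are chosen so that $f_1(\psi^-_N)^2$ and $f_0(\psi^+_{-N})^2$ have order $-1$.

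\emph{Step 2: two vector fields.} Apply Lemma~\ref{lem:control} with $G_1'$, $f_1$, $l=-N$, $r=N$, and $z\in\overline\Omega$. We claim that one may take $B\lesssim e^{-4\kappa N}$. On $\partial G_1'$ we have $|f_1|\lesssim e^{-4\kappa N}$, and the functions $\psi_n^-$, $n\geq0$, are bounded by \eqref{lev}. This settles the case $n,k\geq0$.

For negative indices there is cancellation. Let $J^\flat$ coincide with $J$ for $n\leq0$ and with $M_0$ for $n>0$, and put $\chi:=\psi^-(J^\flat)/W(J^\flat)$. Since $J^\flat$ is close to $M_0$, the solution $\chi$ is holomorphic on $\overline{G_1'}$. On $\partial G_1'$ and for $n\leq1$, we have
\[
\psi_n^-=W(\chi_n+b\,\psi_n^+),\qquad |b|\lesssim1,\quad|\chi_n|\lesssim e^{-ng_0},\quad|\psi_n^+|\lesssim e^{ng_0}.
\]
The function $f_1W^2=A_1D_0^2$ is also holomorphic on $\overline{G_1'}$. Hence the terms with $\chi_n\chi_k$ integrate to zero, and the remaining terms are $\mathcal O(e^{-4\kappa N})$. The claim follows.

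We obtain a holomorphic vector field of size $\mathcal O(Ne^{-4\kappa N})$ on $\mathcal B$. Denote its flow by $\Phi_1^s$. By \eqref{control}, along this flow
\[
\dot\mu=f_1+\mathcal O\big(Ne^{-4\kappa N-2Ng_0}\big)=f_1(R)(1+o(1))
\]
on compact subsets of $\overline\Omega$. Here we used that $|f_1|\asymp e^{2N(u_1+\kappa)}$, and that $g_0+u_1\geq2\kappa$ on $\overline\Omega$ by \eqref{green}. Symmetrically, there is a flow $\Phi_0^s$ along which $\dot\nu=f_0(R)(1+o(1))$.

\emph{Step 3: closing up.} Apply to $R$ the flows $\Phi_0^{s}$ and $\Phi_1^{s}$ in alternation, $N^3$ times in all, with each $s\in\{1,2\}$. Both fields and, by Cauchy's estimates, their derivatives are exponentially small. So all compositions of $\mathcal O(N^3)$ such maps and their inverses are defined and $2$-Lipschitz on the ball of radius $N^{-2}/2$ about $R$. There are $2^{N^3}$ end points in a bounded subset of $\C^{4N+2}$. Hence two of them are at distance at most $e^{-cN^2}$, for some $c>0$.

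Follow the first of these compositions by the inverse of the second, and reduce the result cyclically, merging neighboring flows of the same field. This gives a non-empty cyclically alternating sequence of flows, with non-zero integer times $|s_j|\leq2$, that returns some word $J^0\in\mathcal B$ to within $\mathcal O(e^{-cN^2})$ of itself.

A change of a word by $\mathcal O(e^{-cN^2})$ changes $\mu$ and $\nu$ by at most $e^{-cN^2+\mathcal O(N)}$, which is negligible compared with $f_0$ and $f_1$. In particular, the sequence cannot consist of a single flow. Replace its last point by $J^0$. We get a periodic walk that turns at $N$ for each flow $\Phi_1$ and at $-N$ for each flow $\Phi_0$, with
\[
\theta_j=s_jf_i(R)(1+o(1))\quad\mbox{and}\quad\rho_j=s_js_{j+1}A_0A_1(1+o(1)).
\]
By \eqref{order} and the maximum principle, these relations hold uniformly on $\overline\Omega$.

\emph{Step 4: the spectrum.} We have $|A_0A_1|\gtrsim e^{2\kappa N}$ on $\overline\Omega$. Condition (b) of Lemma~\ref{lem:walk} follows from \eqref{green}. Hence the folded word $M$ is periodic and admissible, and $\sigma(M)\cap\Omega=\varnothing$.

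Let $K$ be a component of $\overline{G_0''}\cup\overline{G_1''}$ that lies in $\{u_0+u_1>-\kappa\}$. Since $A_0A_1$ has no zeros in $K$, formula \eqref{mult} shows that the multiplier $\Lambda$ of $M$ has winding number zero around $K$. So has $\Delta-2\cos t=\Lambda(1-e^{it}/\Lambda)(1-e^{-it}/\Lambda)$ for every real $t$. Thus $\sigma(M)\cap K=\varnothing$, and $\sigma(M)\subset\{u_0+u_1\leq-\kappa\}$. \qed

\subsection{An Extremal Function}

Let $U\neq\varnothing$. For a polynomial $P$ of positive degree, set
\[
e(P):=\inf_M\max_{\sigma(M)}|P|,
\]
where $M$ runs over the admissible periodic words. Fix the degree and the leading coefficient of $P$. The function $e$ is upper semicontinuous, so the set $\mathcal P:=\{P:~e(P)<\min_{\overline U}|P|\}$ is open.

\begin{lemma}
\label{lem:psh}
On each component of $\mathcal P$, the function $\log e$ is plurisubharmonic or identically $-\infty$.
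\end{lemma}

\begin{proof}
Let $P\in\mathcal P$ with $e(P)>0$, and let $Q$ be a sufficiently small polynomial of lower degree. Let $k$ be a power of two and $\omega:=e^{2\pi i/k}$. Take numbers $e_j$ slightly larger than $e(P-\omega^jQ)$. Repeated application of Proposition~\ref{prop:product} to the polynomials $(P-\omega^jQ)/e_j$ gives an admissible periodic word on whose spectrum $|P^k-Q^k|<e_1\cdots e_k$. This spectrum contains a point where $|P|\geq e(P)$, and $|Q|\leq|P|/2$ there because $Q$ is small. Hence
\[
\log e(P)\leq\frac1k\sum_{j=1}^k\log e(P-\omega^jQ)-\frac1k\log\big(1-2^{-k}\big).
\]
Replace $Q$ by $e^{it}Q$, average over $t$, and let $k\to\infty$. This gives the submean inequality on all small circles.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}

Adding a target if necessary, assume that their number $m$ is odd.

\emph{Step 1: a word of period three.} Let $\omega:=e^{2\pi i/3}$ and $a_n(w):=\omega^{-n}w-\sqrt3$. The trace is $a_0a_1a_2-a_0-a_1-a_2=w^3$, so the spectrum lies in $|w|\leq2^{1/3}$. The solution with $\psi_0=0$, $\psi_1=1$ has
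\[
\psi_3=a_1a_2-1=w^2+\sqrt3\,w+2 .
\]
This polynomial has conjugate roots $w_0,\overline w_0$ of modulus $2^{1/2}$. At each of them $\psi$ is a Floquet solution with multiplier $-a_1$, and $|a_1(\overline w_0)|=|a_2(w_0)|=1/|a_1(w_0)|$. So one root is a zero of $\phi_0^+$ and the other is a zero of $\phi_0^-$. By rotation, each $\phi_n^\pm$ has a zero of modulus $2^{1/2}$.

\emph{Step 2: small spectra near the targets.} Let $V:=\{0<\operatorname{Re}w<2,\ |\operatorname{Im}w|<3\}$. Let $T$ be a polynomial of degree $m$ with no critical values in $\overline V$. In this step the targets are the $m$ components of $T^{-1}(V)$.

Fix an odd $k$ with $2^{1/(6k)}\cos(\pi/k)>1$. For $b$ in the rectangle $-1<\operatorname{Re}b<0$, $|\operatorname{Im}b|<1$, choose $s>0$ such that
\[
2^{1/(3k)}s<|\operatorname{Re}b|<2^{1/(2k)}s\cos(\pi/k),
\]
and substitute $w=((T(z)-b)/s)^k$ in the word of Step~1. The spectrum of the resulting sequence lies in $\{|T-b|<|\operatorname{Re}b|\}$. Every number of modulus $2^{1/2}$ has a $k$-th root $w'$ with $|\arg w'|\leq\pi/k$, and then $b+sw'\in V$. Hence each $\phi_n^\pm$ has a zero in each target. The total degree $3km$ of a period is odd. So Lemma~\ref{lem:block} and Hurwitz's theorem give an admissible periodic word with spectrum in the same set.

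Thus $e(T-b)<|\operatorname{Re}b|$ and $T-b\in\mathcal P$. By Lemma~\ref{lem:psh}, $\log e(T-b)$ is subharmonic in the rectangle or identically $-\infty$. It is bounded above and tends to $-\infty$ along a whole side. Therefore $e(T-b)=0$ for all such $b$.

\emph{Step 3: continuation.} Let $P_*$ be a monic polynomial of degree $m$ with one zero in each component of $U$. For large $C$, the preimage of $\overline V$ under $T_*:=CP_*-1/2$ has $m$ components, one in each component of $U$, and they contain no zeros of $P_*$. Enclose them in the components of a regular set $U'\subset U$ whose closure contains no zeros of $P_*$. From now on the targets are the components of $U'$.

For monic $P$ close to $P_*$, apply Step~2 with $T=CP-1/2$ and $b=-1/2$. The components of $T^{-1}(V)$ lie in those of $U'$, and the spectra obtained are arbitrarily close to the zeros of $P$. Hence $e(P)=0$ for all $P$ near $P_*$.

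Let $\mathcal Q$ be the connected open set of monic polynomials of degree $m$ without zeros in $\overline{U'}$, and let $\mathcal Z\neq\varnothing$ be the interior of $\{P\in\mathcal Q:~e(P)=0\}$. If $P\in\mathcal Q$ is a limit point of $\mathcal Z$, then there are spectra of admissible periodic words arbitrarily close to the zeros of $P$. So $e(P)=0$ and $P\in\mathcal P$. In a small ball about $P$, the function $\log e$ equals $-\infty$ on an open subset, and hence everywhere by Lemma~\ref{lem:psh}. Thus $\mathcal Z$ is open and closed in $\mathcal Q$, and in particular $e(z^m)=0$. A periodic word that is admissible for $U'$ and has spectrum close to the origin is admissible for $U$. \qed

\section{Divergence of Pad\'e Approximants}
\label{s:final}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $V_1,V_2,\ldots$ be a countable base of non-empty open subsets of $\C\setminus\{0\}$. Put $U^{(0)}:=\varnothing$. Choose regular sets $U^{(k)}$, each a union of $k$ disks whose closures avoid the origin, such that $V_k$ and every component of $U^{(k-1)}$ contain a component of $U^{(k)}$. Then each of $V_1,\ldots,V_k$ contains a component of $U^{(k)}$. Choose $3=r_0>r_1>\cdots$ tending to zero such that the closure of $D_k:=\{|z|<r_k\}$ misses the closure of $U^{(k)}$.

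We construct half-words $J_k$ and integers $n_0<n_1<\cdots$ such that
\begin{itemize}
\item[(i)] $\sigma(J_k)\subset D_k$, and $J_k$ is admissible for $U^{(k)}$ from $n_k$ on;
\item[(ii)] $J_{k+1}$ coincides with $J_k$ for $n\leq n_k$ and is admissible for $U^{(k)}$ from $n_k$ on;
\item[(iii)] $|F_{J_{k+1}}-F_{J_k}|<2^{-k}$ outside $D_k$.
\end{itemize}
Start with $J_0:=(z,z,\ldots)$ and $n_0:=1$.

Suppose that $J_k$ has been constructed. By Proposition~\ref{prop:small}, there is a periodic word $M$ with spectrum in $D_{k+1}$ that is admissible for $U^{(k+1)}$, and hence for $U^{(k)}$. By Proposition~\ref{prop:join}, there is a word $R$, admissible for $U^{(k)}$ and with spectrum in $D_k$, that leads from the tail of $J_k$ to a word equivalent to $M$. Follow $J_k$ for a very long time and then continue along $R$. By Lemma~\ref{lem:stab}, the resulting half-word has spectrum in $D_k$, is admissible for $U^{(k)}$ from $n_k$ on, and its function \eqref{cf} is as close to $F_{J_k}$ outside $D_k$ as we please.

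Apply Proposition~\ref{prop:remove} to this half-word with $D=D_k$ and $G=D_{k+1}$. We get $J_{k+1}$ with spectrum in $D_{k+1}$ that satisfies (ii) and (iii). Far to the right, $\psi^+(J_{k+1})=W(\phi^+-\mu\phi^-)$, where $\phi^\pm$ belong to a word equivalent to $M$. By Hurwitz's theorem, $J_{k+1}$ is admissible for $U^{(k+1)}$ from some $n_{k+1}>n_k$ on. This completes the construction.

By (iii), the functions $F_{J_k}$ converge locally uniformly in $\overline\C\setminus\{0\}$ to a holomorphic function $F$. Hence $f(\zeta):=F(1/\zeta)$ is entire. By (ii), for fixed $n$ the $n$-th convergent $p_n/q_n$ of $F_{J_k}$ does not depend on $k$ once $n_k\geq n$. Relation \eqref{linsys} passes to the limit, so $[n/n]_F=p_n/q_n$ and $n$ is normal.

If $n_k\leq n<n_{k+1}$, then $q_n=\psi_{n+1}^+(J_{k+1})$, and by (ii) this polynomial has a zero in each of $V_1,\ldots,V_k$. For every non-empty open $V\subset\C$, the set $\{z:~1/z\in V\}$ contains some $V_k$. Then $[n/n]_f$ has a pole in $V$ for all $n\geq n_k$. \qed

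\subsection{Proof of Corollary~\ref{cor:main}}

The first assertion is immediate. For an infinite set $\mathcal N$ of indices and an integer $k$, the set of points at which $|[n/n]_f|>k$ for some $n\in\mathcal N$, $n\geq k$, is open. By Theorem~\ref{thm:main} it is dense. The second assertion now follows from Baire's theorem. \qed

\end{document}
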